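\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\H{\mathcal H}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\conv{\operatorname{conv}}
\def\fav{\operatorname{fav}}

\title[Reverse distortion estimates]{Reverse distortion estimates for quasiconformal mappings in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Astala's bounds for the quasiconformal expansion of Hausdorff dimension and of area are sharp for every planar set, up to an absolute factor in the dilatation. This gives the optimal quantitative form of a theorem of Bishop in the plane.
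\end{abstract}

\maketitle

\section{Introduction}
\noindent
An orientation preserving homeomorphism $\phi:\C\to\C$ of class $W^{1,2}_{loc}$ is called $K$-quasiconformal if
$$|\bar\partial\phi|\leq \frac{K-1}{K+1}\,|\partial\phi|\qquad\text{almost everywhere.}$$
Functions of class $W^{1,2}_{loc}$ which obey this inequality, injective or not, are called $K$-quasiregular. Our general reference for the subject is \cite{AIM}.

Gehring and V\"ais\"al\"a \cite{GV} showed that these mappings can change Hausdorff dimension, and Astala \cite{Ast} determined by how much. He proved that
\begin{equation}\label{area}
|\phi(E)|\leq C_K\,|E|^{1/K}
\end{equation}
if $E\subset\D$ and $\phi$ is the identity off $\D$, and that for every $K$-quasiconformal $\phi$,
\begin{equation}\label{dimension}
\frac1K\left(\frac1{\dim E}-\frac12\right)\leq\frac1{\dim\phi(E)}-\frac12\leq K\left(\frac1{\dim E}-\frac12\right).
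\end{equation}
The examples which show that \eqref{dimension} cannot be improved are very special Cantor sets, built at the same time as the mapping. They give no information on a set which is prescribed in advance. In fact, for the line and its subsets there are strictly better bounds \cite{Smi,NP}.

For arbitrary sets, two basic results are known. Answering a question of Heinonen, Bishop \cite{Bis} proved that every compact set of positive dimension has quasiconformal images of dimension as close to $2$ as we wish. In the opposite direction, Kovalev \cite{Kov} proved that every set of dimension less than $1$ has quasiconformal images of arbitrarily small dimension. Both theorems hold in $\R^n$ too; see \cite{Tys2} for a recent survey. Neither statement says how large $K$ must be, and so they leave open whether some sets are much harder to distort than \eqref{dimension} suggests.

Our main result is that no set is much harder to expand.

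\begin{theorem}\label{teodim}
There is an absolute constant $C$ with the following property. For every Borel set $E\subset\C$ with $\dim E>0$ and every $K\geq1$, there exists a $K$-quasiconformal mapping $\phi:\C\to\C$ such that
\begin{equation}\label{reverse}
\frac1{\dim\phi(E)}-\frac12\leq\frac CK\left(\frac1{\dim E}-\frac12\right).
\end{equation}
\end{theorem}

\noindent
By \eqref{dimension}, the right hand side is optimal for each individual set and each $K$, apart from the value of $C$. Notice that $C$ does not degenerate as $\dim E$ tends to $0$ or to $2$. The second limit is the delicate one. There $E$ may have holes of any shape, and all of them have to be squeezed by a factor comparable to $K$. We do not find the best value of $C$, and \eqref{reverse} says nothing when $K\leq C$.

The same method reverses the area distortion inequality \eqref{area}.

\begin{theorem}\label{teoarea}
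There are absolute constants $c,C>0$ such that, for every measurable $E\subset B(0,1/2)$ and every $K\geq1$, some $K$-quasiconformal mapping $\phi$ which is the identity off $\D$ satisfies
$$|\phi(E)|\geq c\,|E|^{C/K}.$$
\end{theorem}

\noindent
As a complement, we give a quantitative form of Kovalev's theorem. Its proof is much simpler.

\begin{theorem}\label{teocomp}
Let $0<t<1$, $K\geq1$, and define $t'$ by $\frac1{t'}-1=K\left(\frac1t-1\right)$. If $E\subset\C$ and $\H^t(E)=0$, then $\H^{t'}(\phi(E))=0$ for some $K$-quasiconformal mapping $\phi:\C\to\C$.
\end{theorem}

\noindent
Together with \eqref{dimension}, this shows that for every set of dimension $t<1$ the infimum of $\dim\phi(E)$ over $K$-quasiconformal mappings lies between $t/K$ and $t/(K(1-t))$.

Theorem \ref{teodim} applies to the Painlev\'e problem for quasiregular mappings. Say that a compact set $E$ is $K$-removable if all bounded $K$-quasiregular mappings on $\C\setminus E$ are constant. This is the case if $\dim E<2/(K+1)$, by \cite{Ast}. We find that the dimension always determines the critical dilatation up to an absolute factor.

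\begin{coro}\label{cororem}
Let $E\subset\C$ be compact, with $0<t=\dim E\leq1$. Then $E$ is $K$-removable if $K<\frac2t-1$, and it is not $K$-removable if $K>C\left(\frac2t-1\right)$, where $C$ is the constant in \eqref{reverse}.
\end{coro}

Throughout, $c$ and $C$ stand for positive absolute constants whose values may vary from line to line. We write $C_\mu$ for a constant which may also depend on the measure under consideration and on $K$. By $X\simeq Y$ we mean $cY\leq X\leq CY$.

\section{Collapsing maps and patterns}

\subsection{Strategy for the proof of Theorem \ref{teodim}}
We first work with Lipschitz maps which are not injective. Take a Frostman measure $\mu$ on $E$ and a square $Q$. We construct a Lipschitz map which sends some subsquares of $Q$ onto the tiles of a tiling of $Q$, and collapses all the rest onto the edges of the tiles. The subsquares are chosen so that the density of $\mu$ increases on average. When $\dim E$ is close to $2$, the Frostman condition allows the density to double only about once every $1/(2-\dim E)$ scales. So, on average, the tiles are very small.

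If we repeat this operation $N$ times, the Lipschitz constant grows exponentially, but the Dirichlet energy grows only linearly in $N$. An $L^2$ estimate for the Beltrami equation then shows that, for $N\simeq K$, the collapsing map is well approximated on the surviving squares by a $K$-quasiconformal mapping. Hence we lose a fixed proportion of the area only once every $N$ steps. This is the origin of the factor $1/K$ in \eqref{reverse}.

\subsection{Patterns}
Squares are closed and have sides parallel to the axes. We denote by $z_Q$ and $\ell(Q)$ the center and the side length of $Q$, and by $\lambda Q$ the concentric square of side $\lambda\ell(Q)$. When a measure $\mu$ is evaluated on a dyadic square, the half open square is meant, and we put
$$D(Q)=\frac{\mu(Q)}{|Q|}.$$
Homotheties always have positive ratio. For two squares $Q,R$ set
$$\pi_{Q,R}(x)=z_R+\ell(R)\,\frac{x-z_Q}{\max(\ell(Q),2\|x-z_Q\|_\infty)}.$$
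This map sends $Q$ onto $R$ by a homothety, and $\C\setminus Q$ radially onto $\partial R$.

An \emph{$L$-pattern} in a dyadic square $Q$ consists of finitely many pairs of squares $(Q_i,R_i)$, with $Q_i\subset Q$ dyadic, and of an $L$-Lipschitz map $\psi:\C\to Q$, such that:
\begin{itemize}
\item[(P1)] the squares $100Q_i$ are pairwise disjoint and contained in $2Q$, while the squares $R_i$ have disjoint interiors and their union is $Q$;
\item[(P2)] $\psi=\pi_{Q_i,R_i}$ on $100Q_i$, and $\psi=\pi_{Q,Q}$ off $3Q$;
\item[(P3)] $\psi$ maps $\C\setminus\bigcup_iQ_i$ into $\bigcup_i\partial R_i$.
\end{itemize}
Observe that $\ell(R_i)\leq L\,\ell(Q_i)$ and $\ell(Q_i)\leq\ell(Q)/50$. The simplest patterns are the following.

\begin{lemma}\label{lemsimple}
Let $m\geq7$. Suppose we are given either one or four dyadic squares $Q_i\subset Q$ of side $2^{-m}\ell(Q)$, with the $100Q_i$ pairwise disjoint. Let $R_1=Q$ in the first case, and let $R_1,\dots,R_4$ be the quadrants of $Q$ in the second. Then the pairs $(Q_i,R_i)$ belong to an $L$-pattern, with $L$ depending only on $m$.
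\end{lemma}

\begin{proof}
There is a diffeomorphism $H$ of the plane, equal to the identity off $3Q$, which maps each $100Q_i$ onto $\frac12R_i$ by a homothety. Indeed, one shrinks the squares, moves them along disjoint arcs, and dilates them again. Let $\Pi=\pi_{\frac1{200}R_i,R_i}$ on $R_i$ and $\Pi=\pi_{Q,Q}$ off $Q$, and take $\psi=\Pi\circ H$. Up to homotheties there are finitely many configurations for each $m$.
\end{proof}

\subsection{Monotone maps onto a square}
By a theorem of Preiss (see \cite{ACP}), a planar set of positive area has a Lipschitz image which is a square. G\'asp\'ar \cite{Gas} has recently proved this in all dimensions, using proximal maps. The next lemma is a variant of these results. We include a proof because we need the map $g$ to be \emph{monotone}, that is,
$$(g(x)-g(y))\cdot(x-y)\geq0\qquad\text{for all }x,y,$$
and we also need to locate the preimage of the square.

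\begin{lemma}\label{lemmono}
Let $F\subset[0,1]^2$ be a finite union of squares, and let $0<a<|F|/2$. There is a monotone $1$-Lipschitz map $g:\R^2\to\R^2$ such that
$$(0,a)^2\subset g(F)\qquad\text{and}\qquad g^{-1}\bigl((0,a)^2\bigr)\subset(0,1)^2.$$
\end{lemma}

\begin{proof}
Set $q(x)=|x|^2/2$. For $b>0$, let $X_b$ be the class of continuous functions $w$ such that $w-bq$ is even and $2$-periodic in each variable. The convex envelope $w\mapsto\conv w$ maps $X_b$ into itself and does not increase uniform distances. We use two more properties.

(i) If $q-w$ is convex, so is $q-\conv w$. Indeed, the hypothesis means that $w(x+h)+w(x-h)\leq2w(x)+|h|^2$ for all $x,h$. Thus $\conv w(\cdot+h)+\conv w(\cdot-h)$ is a convex minorant of $2w+|h|^2$, and so it is at most $2\conv w+|h|^2$.

(ii) If $\conv w$ is differentiable, its gradient maps the contact set $\{w=\conv w\}$ onto $\R^2$. Indeed, given $y$, any minimum point $x$ of $w(x)-y\cdot x$ is a contact point where the gradient equals $y$.

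Let $\cK$ be the set of $u\in X_a$ such that $u$ and $q-u$ are convex. For $u\in\cK$ we have $0\leq D^2u\leq I$, so the maps $\nabla u$ and $\nabla(q-u)$ are monotone and $1$-Lipschitz. By symmetry, $\partial_ju=0$ when $x_j=0$ and $\partial_ju=a$ when $x_j=1$. Since $\partial_ju$ is nondecreasing in $x_j$, and the same applies to $q-u$,
\begin{equation}\label{eqloc}
x\in(0,1)^2\quad\text{whenever}\quad\nabla u(x)\in(0,a)^2\ \text{ or }\ \nabla(q-u)(x)\in(0,1-a)^2.
\end{equation}

Define $\chi(x)=1-\dist(x,\R^2\setminus F)$ on $[0,1]^2$, and extend it to be even and $2$-periodic in each variable. For $u\in\cK$ put
$$Vu=q-\conv(q-u-\chi),\qquad Tu=\conv(Vu).$$
By (i), $Tu\in\cK$. As $0\leq\chi\leq1$, we have
$$u+\chi\leq Vu\leq u+1,\qquad u\leq Tu\leq Vu.$$
The set $\{u\in\cK:u(0)=0\}$ is nonempty, convex and compact for the uniform distance, and $u\mapsto Tu-Tu(0)$ maps it continuously into itself. By Schauder's theorem, $Tu=u+\lambda$ for some $u\in\cK$ and some constant $\lambda\in[0,1]$.

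Suppose that $\lambda=1$. Then $Vu=u+1$, so the envelope of $q-u-\chi$ is $q-u-1$, with contact set $\{\chi=1\}$. By (ii) and \eqref{eqloc}, a $1$-Lipschitz image of $\{\chi=1\}\cap[0,1]^2$ covers $(0,1-a)^2$. This gives $(1-a)^2\leq1-|F|$, contrary to our choice of $a$.

Therefore $\lambda<1$. Wherever $Vu=Tu$ we have $\chi\leq\lambda<1$. By (ii) and \eqref{eqloc}, the map $g=\nabla u$ has the required properties.
\end{proof}

\subsection{Patterns which increase the density}
From now on we fix $c_0=10^{-4}$ and $\kappa=2^{-20}$, so that
\begin{equation}\label{eqnum}
\frac{c_0}2\log2+\log(1-\kappa)>3\cdot10^{-5}.
\end{equation}

\begin{lemma}\label{lemdens}
There is an absolute constant $L_0$ such that the following holds. Let $\mu$ be a finite measure and $Q$ a dyadic square with $D(Q)>0$. Assume that $\mu$-almost every point of $Q$ lies in a dyadic square $P\subset Q$ with $D(P)\geq2D(Q)$. Then there is an $L_0$-pattern in $Q$ such that
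$$D(Q_i)\geq(1-\kappa)D(Q)\ \text{ for all }i,\qquad\sum_{i:\,D(Q_i)\geq2D(Q)}|R_i|\geq c_0|Q|.$$
\end{lemma}

\begin{proof}
We may assume that $Q=[0,1]^2$ and $D(Q)=1$.

\smallskip
\emph{Step 1. Stopping squares.}
The dyadic squares in $Q$ with $D<1-\kappa$ cover a set of $\mu$-measure at most $1-\kappa$. Consider the maximal dyadic squares $P\subset Q$ with $D(P)\geq2$ which are not contained in any of them. These have total mass at least $\kappa$, and $D(P)<8$ by maximality. So we can choose a finite family $\cP$ of them whose union $F$ has area greater than $\kappa/16$. Every dyadic square between some $P\in\cP$ and $Q$ has density at least $1-\kappa$.

Put $a=\kappa/32$ and $\eta=2^{-11}$, and let $g$ be the map of Lemma \ref{lemmono}. For $P\in\cP$ write
$$y_P=g(z_P),\qquad\rho_P=\ell(P)/\eta.$$
Notice that $g(P)\subset B(y_P,\ell(P))$. If $\rho_P>a/256$ for some $P$, then $P$ contains a dyadic square of side $\eta a/256$ and density at least $2$, and Lemma \ref{lemsimple} ends the proof. So we assume that $\rho_P\leq a/256$ for all $P\in\cP$.

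\smallskip
\emph{Step 2. The tiles.}
For $\omega\in[a/8,3a/8]^2$ let $S=\omega+[0,a/2]^2\subset(0,a)^2$. Among the squares obtained from $S$ by repeated bisection, call $R$ \emph{marked} if it meets $g(P)$ for some $P\in\cP$ with $\rho_P=\ell(R)$. Since $S\subset g(F)$, the maximal marked squares $R_i$ form a finite tiling of $S$. Call $R_i$ \emph{central} if $y_P\in\frac12R_i$ for some $P\in\cP$ with $\rho_P=\ell(R_i)$. We claim that, for a suitable $\omega$,
\begin{equation}\label{eqcentral}
\sum_{R_i\text{ central}}|R_i|\geq c_0|S|.
\end{equation}

In this step distances are taken in the norm $\|\cdot\|_\infty$. Say that $P\in\cP$ is \emph{free} if $\|y_P-y_{P'}\|_\infty>2\rho_{P'}$ for all $P'\in\cP$ with $\rho_{P'}>\rho_P$. Starting from any $P$, pass repeatedly to a larger square which violates this condition. We reach a free square $P^*$ with $\rho_{P^*}\geq\rho_P$ and $\|y_P-y_{P^*}\|_\infty\leq4\rho_{P^*}$.

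For each value $\rho$, choose a maximal family of free squares with $\rho_P=\rho$ whose points $y_P$ are more than $\rho$ apart. Let $\cF$ be the union of these families. Every point of $(0,a)^2$ is then within distance $6\rho_P$ of $y_P$ for some $P\in\cF$. The square $S_*=[3a/8,5a/8]^2$ is contained in $S$ for all $\omega$, and $6\rho_P<a/16$. By covering $\frac12S_*$ we get
$$\sum_{P\in\cF,\ y_P\in S_*}\rho_P^2\geq\frac1{144}\cdot\frac{a^2}{64}=\frac{|S|}{2304}.$$

Now choose $\omega$ uniformly at random, and let $P$ be as in this sum. With probability $1/4$, we have $y_P\in\frac12R$ for a square $R$ of side $\rho_P$ obtained by bisection of $S$. This $R$ is marked. It is also maximal, because a larger marked square containing it would provide $P'$ with $\rho_{P'}>\rho_P$ and $\|y_P-y_{P'}\|_\infty\leq\rho_{P'}+\ell(P')$, whereas $P$ is free. So $R$ is a central tile, and different $P\in\cF$ give different tiles. The expected value of the sum in \eqref{eqcentral} is thus at least $|S|/9216$. This proves the claim, and we fix $\omega$ accordingly.

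\smallskip
\emph{Step 3. The squares $Q_i$.}
If $R_i$ is central, let $Q_i$ be a square $P$ as in the definition. Otherwise, take $P\in\cP$ with $z_{R_i}\in g(P)$. By the maximality of $R_i$ we have $\rho_P\leq\ell(R_i)$, and we let $Q_i$ be the dyadic square of side $\eta\ell(R_i)$ which contains $P$. In both cases
$$\ell(Q_i)=\eta\,\ell(R_i),\qquad y_i:=g(z_{Q_i})\in\tfrac12R_i,\qquad D(Q_i)\geq1-\kappa,$$
and $D(Q_i)\geq2$ in the central case. As $g$ is $1$-Lipschitz and $100\sqrt2\,\eta<1/8$,
\begin{equation}\label{eqinside}
g(200Q_i)\subset\tfrac34R_i.
\end{equation}
Hence the squares $200Q_i$ are pairwise disjoint and contained in $Q$.

\smallskip
\emph{Step 4. The map.}
For a square $R$, a point $y\in\frac12R$ and a vector $v\neq0$, let $e_R(y,v)$ be the point where the ray from $y$ in the direction $v$ meets $\partial R$. This point is a $C$-Lipschitz function of $y$ and a $C\ell(R)$-Lipschitz function of $v/|v|$.

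We first define a map $\widetilde\psi$ on $g^{-1}(R_i)$. On $Q_i$ it is the homothety onto $R_i$. Let $0\leq\theta_i\leq1$ be a $C/\ell(Q_i)$-Lipschitz function, equal to $1$ on $100Q_i$ and to $0$ off $200Q_i$. For $x\in g^{-1}(R_i)$ outside the interior of $Q_i$, set
\begin{align*}
v_i(x)&=(1-\theta_i(x))\,(g(x)-y_i)+\dist(g(x),\partial R_i)\,\frac{x-z_{Q_i}}{|x-z_{Q_i}|},\\
\widetilde\psi(x)&=e_{R_i}\bigl(\theta_i(x)z_{R_i}+(1-\theta_i(x))y_i,\ v_i(x)\bigr).
\end{align*}
The key point is that, by monotonicity, the two terms in $v_i$ have nonnegative inner product. On $200Q_i$ we deduce from \eqref{eqinside} that $|v_i|\geq\ell(R_i)/8$. Off $200Q_i$,
$$|v_i|^2\geq|g-y_i|^2+\dist(g,\partial R_i)^2\geq\tfrac12\dist(y_i,\partial R_i)^2\geq\ell(R_i)^2/32.$$
The local Lipschitz constant of $v_i$ is at most $C/\eta$, so the same holds for $\widetilde\psi$. Moreover, $\widetilde\psi=\pi_{Q_i,R_i}$ on $100Q_i$, and $\widetilde\psi(x)=g(x)$ when $g(x)\in\partial R_i$.

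It remains to treat the points $x$ such that $g(x)$ is not in the interior of $S$. Pick $x_0\in Q$ with $g(x_0)=z_S$. Let $0\leq\theta\leq1$ be $C$-Lipschitz, equal to $0$ on $Q$ and to $1$ off $2Q$. Let $p:\C\to Q$ be $C$-Lipschitz, equal to $x_0$ on $2Q$ and to $z_Q$ off $3Q$. Set
$$v(x)=(1-\theta(x))\,(g(x)-z_S)+\theta(x)\,(x-p(x)),\qquad\widetilde\psi(x)=e_S(z_S,v(x)).$$
For such $x$ we have $|x-x_0|\geq|g(x)-z_S|\geq a/4$. Monotonicity gives $|v|\geq a/8$ on $2Q$, and $|v|\geq1/2$ elsewhere. Thus $\widetilde\psi$ again has bounded local Lipschitz constant. It equals $\pi_{Q,S}$ off $3Q$. If $g(x)\in\partial S$, then $x\in Q$ and $\widetilde\psi(x)=g(x)$.

These definitions, made on finitely many closed sets, agree on the overlaps. So $\widetilde\psi$ is Lipschitz on $\C$ with an absolute constant, and it maps $\C\setminus\bigcup_iQ_i$ into $\bigcup_i\partial R_i$. We obtain the pattern by applying the homothety from $S$ onto $Q$ to the map $\widetilde\psi$ and to the tiles $R_i$.
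\end{proof}

\section{From collapsing maps to quasiconformal mappings}

\subsection{An estimate for the Beltrami equation}
A quasiconformal mapping is \emph{principal} if it is conformal near $\infty$, with $f(z)=z+O(1/z)$. Every measurable coefficient with compact support and supremum norm less than $1$ is the Beltrami coefficient of a principal mapping \cite[Chapter 5]{AIM}.

\begin{lemma}\label{lembeltrami}
Let $\Psi:\C\to\C$ be Lipschitz, with Jacobian $J_\Psi\geq0$ almost everywhere. Assume that $\Psi$ is the identity off a compact set $X$ and is holomorphic on an open set $\Omega$. Then for each $K\geq1$ there is a principal $K$-quasiconformal mapping $f$, conformal on $\Omega$ and off $X$, such that
$$\int_\Omega|f'-\Psi'|^2\leq\frac2{K+1}\int_\C|\bar\partial\Psi|^2.$$
\end{lemma}

\begin{proof}
Since $J_\Psi\geq0$, we can write $\bar\partial\Psi=\nu\,\partial\Psi$ with $|\nu|\leq1$, where $\nu=0$ on $\Omega$ and off $X$. Let $k=\frac{K-1}{K+1}$ and let $f$ be the principal solution of $\bar\partial f=k\nu\,\partial f$. The function $h=f-\Psi$ has its gradient in $L^2(\C)$, so $\|\partial h\|_2=\|\bar\partial h\|_2$. Further,
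$$\bar\partial h=k\,\nu\,\partial h-(1-k)\,\bar\partial\Psi.$$
By convexity,
$$\int_\C|\partial h|^2=\int_\C|\bar\partial h|^2\leq k\int_{\C\setminus\Omega}|\partial h|^2+(1-k)\int_\C|\bar\partial\Psi|^2.$$
We subtract $\int_{\C\setminus\Omega}|\partial h|^2$ from both sides and recall that $1-k=2/(K+1)$.
\end{proof}

\subsection{Iteration of patterns}
By an \emph{$L$-system} we mean a family $\cA$ of dyadic squares, together with an $L$-pattern in each $Q\in\cA$ whose squares $Q_i$ belong to $\cA$. In addition, some pairs of each pattern are declared \emph{favorable}, in such a way that
\begin{equation}\label{eqfav}
\sum_{(Q_i,R_i)\text{ favorable}}|R_i|\geq c_0|Q|.
\end{equation}
The squares $Q_i$ are the children of $Q$, and we set $w(Q_i,Q)=\ell(R_i)/\ell(Q)$. A descendant $P$ of order $n$ of $Q$ is joined to $Q$ by a unique chain of $n$ pairs. We let $w(P,Q)$ be the product of the $n$ corresponding ratios, and $\fav(P,Q)$ the number of favorable pairs in the chain. By (P1), the squares $100P$ of a given order $n\geq1$ are pairwise disjoint and contained in $2Q$.

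\begin{lemma}\label{lemblock}
For each $L\geq1$ there is $c_1\in(0,1/2)$ such that the following holds. Let $\cA$ be an $L$-system and suppose that $N=\lfloor c_1K\rfloor\geq1$. Then for each $Q\in\cA$ there exist a $K$-quasiconformal mapping $f_Q$, equal to the identity off $50Q$, and a family $\cC(Q)$ of descendants of $Q$ of order $N$, such that:
\begin{itemize}
\item[(a)] if $P\in\cC(Q)$, then $f_Q$ is conformal in the interior of $100P$, and
$$|f_Q'(z_P)|\,\ell(P)\simeq w(P,Q)\,\ell(Q);$$
\item[(b)] if $P\in\cC(Q)$, then $\fav(P,Q)\geq c_0N/2$;
\item[(c)] $\sum_{P\in\cC(Q)}w(P,Q)^2\geq c_0/4$.
\end{itemize}
\end{lemma}

\begin{proof}
We define Lipschitz maps $\psi_n$, and squares $R_P$ of side $w(P,Q)\ell(Q)$ indexed by the descendants $P$ of order $n$. The $R_P$ will tile $Q$, and we will have $\psi_n=\pi_{P,R_P}$ on $100P$. For $n=1$ we use the pattern in $Q$.

To pass from $n$ to $n+1$, let $h_P$ be the homothety from $P$ onto $R_P$, and let $\psi^P$ be the map of the pattern in $P$. On $100P$ we replace $\psi_n$ by $h_P\circ\psi^P$. The new tiles are the images under $h_P$ of the tiles of this pattern. By (P2), the map changes only on $3P$, and
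$$\int_{3P}|D(h_P\circ\psi^P)|^2\leq9L^2|R_P|.$$
Summing over $P$ and $n$, we get
$$\int_{3Q}|D\psi_N|^2\leq9L^2N|Q|.$$
By (P3), the Jacobian of $\psi_N$ vanishes almost everywhere outside the descendants of order $N$.

In the rest of the proof $P$ runs over these descendants. We modify $\psi_N$ to obtain a map $\Psi$ as follows.
\begin{itemize}
\item On $100P$, we let $\Psi$ be the homothety onto $R_P$. Its ratio is $\lambda_P=\ell(R_P)/(100\ell(P))$.
\item Off $4Q$, we let $\Psi$ be the identity.
\item On each ray from $z_Q$, we map the segment between $\partial(3Q)$ and $\partial(4Q)$ affinely onto the segment between $\partial Q$ and $\partial(4Q)$, preserving the order.
\end{itemize}
Then $\Psi$ is Lipschitz, $J_\Psi\geq0$, and $\int|\bar\partial\Psi|^2\leq CL^2N|Q|$. Lemma \ref{lembeltrami} gives a principal $K$-quasiconformal mapping $f$, conformal off $4Q$ and inside each $100P$, with
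$$\sum_P\int_{100P}|f'-\lambda_P|^2\leq CL^2c_1|Q|.$$
Call $P$ bad if $|f'(z_P)-\lambda_P|>\lambda_P/2$. In that case the mean value inequality on $B(z_P,50\ell(P))$ shows that the corresponding integral is at least $\frac\pi{16}|R_P|$. If $c_1$ is small enough, the tiles of the bad squares therefore have total area at most $c_0|Q|/4$.

By \eqref{eqfav}, the average of $\fav(P,Q)$ with weights $|R_P|/|Q|$ is at least $c_0N$. Since $\fav(P,Q)\leq N$, the tiles with $\fav(P,Q)\geq c_0N/2$ have total area at least $c_0|Q|/2$. Let $\cC(Q)$ consist of the squares $P$ with this property which are not bad. Then (b) and (c) hold, and $f$ satisfies (a).

Finally we cut $f$ off. Choose coordinates in which $B(z_Q,3\ell(Q))=\D$. Then $4Q\subset\D$ and $B(0,8)\subset50Q$. By the area theorem, $|f(z)-z|\leq1/3$ and $|f'(z)-1|\leq1/9$ for $|z|\geq4$. Let $0\leq\xi\leq1$ be $\frac14$-Lipschitz, equal to $1$ on $B(0,4)$ and to $0$ off $B(0,8)$, and put
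$$f_Q(z)=z+\xi(z)(f(z)-z).$$
For $|z|\geq4$ we have $\|Df_Q-I\|\leq1/3$, so the dilatation there is at most $2\leq K$. Thus $f_Q$ is $K$-quasiregular and equals the identity near $\infty$. By Stoilow's factorization it is a homeomorphism.
\end{proof}

\subsection{The main lemma}
Keep the assumptions of Lemma \ref{lemblock}, and fix $Q_0\in\cA$. Let
$$\cG_0=\{Q_0\},\qquad\cG_{j+1}=\bigcup_{Q\in\cG_j}\cC(Q),$$
and write $w(P)=w(P,Q_0)$, with $w(Q_0)=1$. Each $P\in\cG_j$ is a descendant of $Q_0$ of order $jN$, and
\begin{equation}\label{eqgen}
\fav(P,Q_0)\geq\frac{c_0\,jN}2,\qquad\sum_{P\in\cG_j}w(P)^2\geq\Bigl(\frac{c_0}4\Bigr)^j.
\end{equation}

\begin{lemma}\label{mainlem}
There are $K$-quasiconformal mappings $\Phi_j$, $j\geq0$, and $\Phi$, all equal to the identity off $50Q_0$, with the following properties. If $P\in\cG_j$, then $\Phi(50P)=\Phi_j(50P)$, the mapping $\Phi_j$ is conformal in the interior of $100P$, and
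\begin{equation}\label{eqder}
A^{-j-1}\leq\frac{|\Phi_j'(x)|\,\ell(P)}{w(P)\,\ell(Q_0)}\leq A^{j+1}\qquad\text{for }x\in50P,
\end{equation}
where $A>1$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\Phi_0$ be the identity. Define $\Phi_{j+1}=\Phi_j\circ f_Q$ on $50Q$ for each $Q\in\cG_j$, and $\Phi_{j+1}=\Phi_j$ elsewhere. The mapping $f_Q$ preserves $50Q$, where $\Phi_j$ is conformal. So $\Phi_{j+1}$ is $K$-quasiconformal, and it is conformal inside $100P$ for $P\in\cC(Q)$.

By Koebe's distortion theorem, $|\Phi_j'|\simeq|\Phi_j'(z_Q)|$ on $50Q$. Together with (a), this gives
$$|\Phi_{j+1}'(z_P)|\,\ell(P)\simeq w(P,Q)\,|\Phi_j'(z_Q)|\,\ell(Q),$$
and \eqref{eqder} follows by induction. By construction, $\Phi_i(50P)=\Phi_j(50P)$ for $P\in\cG_j$ and $i\geq j$. We take for $\Phi$ the uniform limit of a subsequence.
\end{proof}

\section{Quasiconformal expansion of area}

\begin{proof}[\bf Proof of Theorem \ref{teoarea}]
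We may assume that $|E|>0$. We may also assume that $K$ exceeds a large absolute constant, since otherwise the identity works. Let $\mu$ be the area measure on $E$, and let $\cA$ be the family of dyadic squares with $D(Q)>0$. We define a system on $\cA$.

If $D(Q)<1/2$, Lemma \ref{lemdens} applies by Lebesgue's density theorem. We use its pattern, and declare favorable the pairs with $D(Q_i)\geq2D(Q)$. If $D(Q)\geq1/2$, we apply Lemma \ref{lemsimple} to a single square $Q_1$ of side $2^{-7}\ell(Q)$ with $D(Q_1)\geq D(Q)$, and declare this pair favorable. This is an $L$-system with $L$ absolute, so $N\simeq K$.

Among the dyadic squares of side $2^{-7}$ which meet $B(0,1/2)$ there is one, $Q_0$, with $D(Q_0)\geq|E|/\pi$. Notice that $50Q_0\subset\D$. Let $j$ be the least integer such that
$$10^{-5}jN\geq\log(\pi/|E|).$$
We claim that $D(P)\geq1/2$ for all $P\in\cG_j$. Once the density reaches $1/2$ along a chain, it never decreases. So if $D(P)<1/2$, all the pairs in the chain of $P$ come from Lemma \ref{lemdens}. Then \eqref{eqgen} and \eqref{eqnum} give $D(P)\geq D(Q_0)\exp(10^{-5}jN)\geq1$, a contradiction.

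From \eqref{eqder} and \eqref{eqgen} we now get
$$|\Phi_j(E)|\geq\frac12\,A^{-2j-2}|Q_0|\sum_{P\in\cG_j}w(P)^2\geq c\,\Bigl(\frac{c_0}{4A^2}\Bigr)^j.$$
Since $j\leq1+\frac CK\log(\pi/|E|)$, the mapping $\phi=\Phi_j$ is as required.
\end{proof}

\section{Quasiconformal expansion of Hausdorff dimension}

We use Frostman's lemma \cite[Theorem 8.8]{Mat}. If $E$ is Borel and $0<s<\dim E$, there is a nonzero measure $\mu$, with compact support contained in $E$, such that
\begin{equation}\label{frostman}
\mu(B(x,r))\leq r^s\qquad\text{for all }x\in\C,\ r>0.
\end{equation}
In particular, $\mu(Q)\leq\ell(Q)^s$ for every square $Q$.

\begin{lemma}\label{lemsystem}
Let $1/3\leq s<2$ and let $\mu$ be a finite measure, singular with respect to area. Then the dyadic squares of positive measure carry an $L$-system, with $L$ absolute, which has the following property. For some $\sigma$ with $0<\sigma\leq C(2-s)$, we have
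\begin{equation}\label{eqgain}
\frac{\mu(P)}{\ell(P)^s}\geq\exp(10^{-5}n)\,w(P,Q)^\sigma\,\frac{\mu(Q)}{\ell(Q)^s}
\end{equation}
whenever $P$ is a descendant of $Q$ of order $n$ with $\fav(P,Q)\geq c_0n/2$.
\end{lemma}

\begin{proof}
Write $\Theta(Q)=\mu(Q)/\ell(Q)^s$, and fix $\varepsilon_0>0$ with $\varepsilon_0\log L_0\leq10^{-5}$.

Assume first that $2-s\leq\varepsilon_0$, and put $\sigma=2-s$. As $\mu$ is singular, its dyadic densities tend to infinity $\mu$-almost everywhere. So Lemma \ref{lemdens} provides a pattern in every square of positive measure. We declare favorable the pairs with $D(Q_i)\geq2D(Q)$. Since $\ell(R_i)\leq L_0\ell(Q_i)$,
$$\frac{\Theta(Q_i)}{\Theta(Q)}=\frac{D(Q_i)}{D(Q)}\left(\frac{\ell(Q_i)}{\ell(Q)}\right)^\sigma\geq\frac{D(Q_i)}{D(Q)}\,\exp(-10^{-5})\,w(Q_i,Q)^\sigma.$$
Multiplying along the chain and using \eqref{eqnum}, we obtain \eqref{eqgain}.

Assume now that $2-s>\varepsilon_0$, and put $\sigma=123$. Split $Q$ into dyadic squares of side $2^{-60}\ell(Q)$, and call heavy those of mass at least $2^{-121}\mu(Q)$. The heavy squares carry at least half of $\mu(Q)$.

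If there are four heavy squares $Q_i$ with the $100Q_i$ pairwise disjoint, we apply Lemma \ref{lemsimple} to them. Here $w(Q_i,Q)=1/2$ and $\Theta(Q_i)\geq2^{-121}\Theta(Q)$. Otherwise there are at most $3\cdot201^2$ heavy squares, so one of them, $Q_1$, has mass at least $2^{-18}\mu(Q)$. We apply Lemma \ref{lemsimple} to $Q_1$ alone. Here $w(Q_1,Q)=1$ and $\Theta(Q_1)\geq2^{60s-18}\Theta(Q)$.

In both situations $\Theta(Q_i)\geq4\,w(Q_i,Q)^\sigma\,\Theta(Q)$. We declare all pairs favorable, and \eqref{eqgain} follows.
\end{proof}

Sets of small dimension need a preliminary deformation, given by the gradient of a convex potential of the Frostman measure. Mappings of this type are taken from the work of Kovalev and Maldonado \cite{KM,Kov}.

\begin{lemma}\label{lemsmall}
Let $E$ be a Borel set, $0<s<\dim E$, and $K\geq1$. There is a $K$-quasiconformal mapping $\phi$ such that
$$\frac1{\dim\phi(E)}\leq1+\frac1{Ks}.$$
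\end{lemma}

\begin{proof}
Let $\mu$ be as in \eqref{frostman}, let $\alpha=1/K$, and set
$$\phi(z)=\int|z-y|^{\alpha-1}(z-y)\,d\mu(y).$$
The differential of $|z|^{\alpha-1}z$ is a symmetric matrix with eigenvalues $\alpha|z|^{\alpha-1}$ and $|z|^{\alpha-1}$, and it is locally square integrable. Hence $\phi$ is continuous, $\phi\in W^{1,2}_{loc}$, and $D\phi$ is symmetric with
$$\alpha\,U\cdot I\leq D\phi\leq U\cdot I,\qquad U(z)=\int|z-y|^{\alpha-1}\,d\mu(y).$$
If $r=|z-z'|>0$, integrating the differential of the kernel along the segment $[z,z']$ gives
$$(\phi(z)-\phi(z'))\cdot(z-z')\geq\alpha r^2\int(|z-y|+r)^{\alpha-1}\,d\mu(y).$$
Therefore $\phi$ is injective and proper, and so it is $K$-quasiconformal. The last inequality also yields
$$|\phi(z)-\phi(z')|\geq\frac\alpha2\,r^\alpha\mu(\overline B(z,r)).$$
Apply this to two points which realize the diameter of a compact set $V$. Since $\mu(V)\leq(\diam V)^s$, we get
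$$\diam\phi(V)\geq\frac\alpha2\,\mu(V)^{1+\alpha/s}.$$
The lemma follows from the mass distribution principle, applied to the image of $\mu$ under $\phi$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teodim}]
Let $t=\dim E$. If $t=2$, or if $K$ is below an absolute constant $K_0$, the identity works.

\smallskip
\emph{The case $1/2\leq t<2$.}
Choose $s\in[1/3,t)$ with $2-s\leq2(2-t)$, and take $\mu$ as in \eqref{frostman}. It is singular, because $|E|=0$. Apply Lemma \ref{mainlem} to the system of Lemma \ref{lemsystem} and to any dyadic square $Q_0$ with $\mu(Q_0)>0$. For $K\geq K_0$ we have $N\simeq K$. Put
$$\beta=\frac{10^{-5}N}{2\sigma}\geq\frac{cK}{2-t}.$$
If $K_0$ is large enough, then $\beta\geq\log A$.

Let $P\in\cG_j$. Since $\mu(P)\leq\ell(P)^s$, we deduce from \eqref{eqgen} and \eqref{eqgain} that $w(P)\leq C_\mu e^{-2\beta j}$. By Lemma \ref{mainlem},
\begin{equation}\label{eqsize}
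\diam\Phi(50P)\leq C_\mu\,e^{-\beta j},\qquad w(P)^2\leq C_\mu\,A^{2j}\,|\Phi(50P)|.
\end{equation}

The compact set $E_0=\bigcap_j\bigcup_{P\in\cG_j}50P$ is contained in $\supp\mu\subset E$, because every $P\in\cG_j$ has positive mass and $\ell(P)\to0$ as $j\to\infty$. We construct a probability measure $m$ on $\Phi(E_0)$ by sharing the mass of $\Phi(50Q)$ among the sets $\Phi(50P)$, $P\in\cC(Q)$, in proportion to $w(P,Q)^2$. By Lemma \ref{lemblock}(c) and \eqref{eqsize}, for $P\in\cG_j$,
$$m(\Phi(50P))\leq\Bigl(\frac4{c_0}\Bigr)^jw(P)^2\leq C_\mu\,A_1^j\,|\Phi(50P)|,\qquad A_1=\frac{4A^2}{c_0}.$$

Given a disk $B$ of radius $r<1$, take $j$ with $e^{-\beta j}\leq r<e^{-\beta(j-1)}$. The sets $\Phi(50P)$, $P\in\cG_j$, which meet $B$ are pairwise disjoint, and they lie in a disk of radius $C_\mu r$. Thus
$$m(B)\leq C_\mu\,A_1^j\,r^2\leq C_\mu\,r^{2-(\log A_1)/\beta}.$$
We conclude that
$$\dim\Phi(E)\geq2-\frac{\log A_1}\beta\geq2-\frac{C(2-t)}K.$$
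The right hand side is at least $1$ if $K_0$ is large enough. As $2-t\leq4\left(\frac1t-\frac12\right)$, we obtain \eqref{reverse} for $\phi=\Phi$.

\smallskip
\emph{The case $0<t<1/2$.}
Here $\frac1t\simeq\frac1t-\frac12$. If $Kt\leq2$, Lemma \ref{lemsmall} with $s=t/2$ gives
$$\frac1{\dim\phi(E)}-\frac12\leq\frac12+\frac2{Kt}\leq\frac3{Kt}.$$
If $Kt>2$, the same lemma gives a $\frac2t$-quasiconformal mapping $\phi_1$ with $\dim\phi_1(E)\geq1/2$. By what we have already proved, there is a $\frac{Kt}2$-quasiconformal mapping $\phi_2$ such that
$$\frac1{\dim\phi_2(\phi_1(E))}-\frac12\leq\frac C{Kt}.$$
So we can take $\phi=\phi_2\circ\phi_1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cororem}]
The first assertion is Astala's. If $K>C\left(\frac2t-1\right)$, the mapping in \eqref{reverse} satisfies $\dim\phi(E)>1$. Then $\phi(E)$ supports a Frostman measure of exponent greater than $1$. Its Cauchy transform $h$ is bounded, nonconstant and holomorphic off $\phi(E)$. Hence $h\circ\phi$ is a bounded nonconstant $K$-quasiregular mapping on $\C\setminus E$.
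\end{proof}

\section{Quasiconformal compression of small sets}

We combine nested radial stretchings, as in the examples of \cite{Ast}, with the ball growth procedure of Jerrard \cite{Jer} and Sandier \cite{San}.

\begin{proof}[\bf Proof of Theorem \ref{teocomp}]
Since $\H^t(E)=0$, there are closed disks $B_i$ of radii $r_i$, with $\sum_ir_i^t\leq1$, such that each point of $E$ lies in infinitely many of them. Put $\tau_i=(1-t)\log r_i\leq0$.

Fix $n$. We let a finite family of disjoint closed disks evolve for times $\tau\leq0$, starting from the empty family.
\begin{itemize}
\item At time $\tau_i$, for $i\leq n$, the disk $B_i$ is added.
\item Whenever two disks meet, they are replaced by a disk which contains both and whose radius is the sum of their radii. This is repeated until the disks are disjoint.
\item Between these events the centers stay fixed and the radii grow proportionally to $e^\tau$.
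\end{itemize}
There are finitely many events, and we count time $0$ as one of them. The sum of the radii never exceeds $\sum_ir_ie^{-\tau_i}\leq1$.

Between two consecutive event times $\tau<\tau'$, each disk $B(x,r)$ grows to $B(x,r')$, with $r'=e^{\tau'-\tau}r$. Consider the map which is the identity outside the grown disks and which, on $B(x,r')$, equals
$$z\mapsto x+(z-x)\left(\frac{\max(|z-x|,r)}{r'}\right)^{K-1}.$$
It preserves $B(x,r')$, and it is $K$-quasiconformal and $K$-Lipschitz. On $B(x,r)$ it is a homothety of ratio $e^{-(K-1)(\tau'-\tau)}$. Let $\phi_n$ be the composition of these maps, the earliest being applied first.

If $B$ is a disk present just after the events at time $\tau$, then the earlier maps preserve $B$, and the later ones compose to a homothety of ratio $e^{(K-1)\tau}$ on $B$. So, along the orbit of almost every point, all the factors but at most one are locally homotheties of ratio at most $1$. Consequently $\phi_n$ is $K$-quasiconformal, and each initial part of the composition is $K$-Lipschitz. Taking for $B$ the disk which contains $B_i$ at time $\tau_i$, we get
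$$\diam\phi_n(B_i)\leq2Kr_i\,e^{(K-1)\tau_i}=2K\,r_i^{t/t'},\qquad i\leq n.$$

Since $|\phi_n(z)-z|\leq2$, a subsequence converges locally uniformly to a $K$-quasiconformal mapping $\phi$. Then $\sum_i(\diam\phi(B_i))^{t'}<\infty$, and therefore $\H^{t'}(\phi(E))=0$.
\end{proof}

\section{Sharpness of the results}

By \eqref{dimension} and \eqref{area}, the dependence on $K$ in Theorems \ref{teodim} and \ref{teoarea} has the right order. The constant in \eqref{reverse} cannot be taken equal to $1$. Indeed, Smirnov \cite{Smi} proved that $\dim\phi(\R)\leq1+k^2$, where $k=\frac{K-1}{K+1}$. Equivalently,
$$\frac1{\dim\phi(\R)}-\frac12\geq\frac K{K^2+1}.$$
Letting $K\to\infty$, we see that $C\geq2$. Conversely, Theorem \ref{teodim} with $E=\R$ shows that Smirnov's bound has the correct order as $k\to1$:
$$\frac{4K}{(K+1)^2}\leq2-\sup_\phi\dim\phi(\R)\leq\frac{2C}K,$$
where the supremum runs over all $K$-quasiconformal mappings.

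Finally, the restriction $t<1$ in Theorem \ref{teocomp} is essential. For every $t\in[1,2)$, Tyson \cite{Tys1} constructed compact planar sets of dimension $t$ whose dimension no quasiconformal mapping can decrease. So the upper bound in \eqref{dimension}, unlike the lower one, has no converse valid for all sets.

\end{document}
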